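\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,latexsym,enumerate}
\usepackage[margin=1in]{geometry}
\title{Generic Cantor Spectrum and the Converse of\\ Gap Labeling for Planar Tilings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theo}{Theorem}
\newtheorem{defini}{Definition}
\newtheorem{proposi}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{coro}{Corollary}

\newcommand{\RM}{{\mathbb R}}
\newcommand{\ZM}{{\mathbb Z}}
\newcommand{\CM}{{\mathbb C}}
\newcommand{\EM}{{\mathbb E}}
\newcommand{\PM}{{\mathbb P}}
\newcommand{\Tt}{{\mathcal T}}
\newcommand{\Ll}{{\mathcal L}}
\newcommand{\Ee}{{\mathcal E}}
\newcommand{\Qq}{{\mathcal Q}}
\newcommand{\Bb}{{\mathcal B}}
\newcommand{\Dd}{{\mathcal D}}
\newcommand{\Kk}{{\mathcal K}}
\newcommand{\FG}{{\mathfrak F}}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
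\newcommand{\proof}{\noindent {\it Proof. }}
\newcommand{\qed}{\hfill $\Box$\medskip}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Consider a real tight-binding Hamiltonian of finite range on a planar tiling which is aperiodic, repetitive and of finite local complexity. We prove that adding a generic continuous potential turns its spectrum into a Cantor set. If the tiling has uniform patch frequencies, then generically every number allowed by the gap labeling theorem is the label of an open gap. The main step applies to every bounded real symmetric operator of finite range in the plane: an arbitrarily small potential opens a spectral gap at any prescribed energy.
\end{abstract}

\section{Main Results}

Consider a tiling $\Tt$ of $\RM^2$ which is aperiodic, repetitive and of finite local complexity, and let $\Xi$ be its transversal. Let $H$ be a real Hamiltonian of finite range on $\Tt$ (definition \ref{def-ham}). Examples are the adjacency operator of a Penrose tiling, and the Laplacian of $\ZM^2$ decorated by an aperiodic minimal subshift. Each $V\in C(\Xi,\RM)$ defines a potential.

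When $\Tt$ has uniform patch frequencies, let $\FG\subset\RM$ be the group they generate. The gap labeling theorem says that the integrated density of states of $H+V$ takes values in $\FG$ on spectral gaps. It does not say that any gap exists. We prove that generically all of them do.

\begin{theo}
\label{thm-main}
For $V$ in a dense $G_\delta$ subset of $C(\Xi,\RM)$ the following holds.
\begin{enumerate}[(i)]
\item The spectrum of $H+V$ is a Cantor set.
\item If $\Tt$ has uniform patch frequencies, the labels of the bounded gaps of $H+V$ are exactly the elements of $\FG\cap(0,1)$.
\end{enumerate}
\end{theo}

No assumption is made on the size of $V$, and $\Tt$ need not be a product or be approximable by periodic tilings. The theorem rests on a statement in which no dynamics appears.

\begin{theo}
\label{thm-gap}
For all $D,\varepsilon>0$ there is $\gamma>0$ with the following property. Let $\Gamma\subset\RM^2$ have at most $D$ points in each unit square. Let $H$ be a real symmetric operator on $\ell^2(\Gamma)$ with $\|H\|\le1$ and $H_{xy}=0$ for $|x-y|>1$. Then there is a potential $W:\Gamma\to[-\varepsilon,\varepsilon]$ such that $H+W$ has no spectrum in $(-\gamma,\gamma)$.
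\end{theo}

Applying this at each rational energy, and using Baire's theorem, gives

\begin{coro}
For generic $V\in\ell^\infty(\ZM^2,\RM)$ the spectrum of the discrete Schr\"odinger operator with potential $V$ is nowhere dense.
\end{coro}

\noindent {\it Idea of the proof.} Adding a small imaginary potential makes $H$ invertible. The squared entries of the inverse are then the conductances of an electrical network. The imaginary part can be traded for small real potentials while the conductivity of this network stays bounded (sections \ref{ssec-halving} and \ref{ssec-shift}). Where the conductance of a box is bounded, a local perturbation lowers it by a definite fraction (section \ref{ssec-analytic}). In the plane, and this is where the dimension enters, bounded conductivity means bounded conductance at all scales. So the gain can be repeated until the network is so weak that the remaining imaginary part can be removed.

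\vspace{.1cm}

The proof gives no useful bound on $\gamma$. It says nothing about a particular potential such as $V=0$, nor about dimensions $d\ge3$.

\section{Historic Background}

Gap labeling was introduced by Johnson and Moser \cite{JM82} and by Bellissard \cite{Be86} in order to describe the Cantor spectra of aperiodic Schr\"odinger operators. The labels lie in the image under a trace of the $K_0$-group of the $C^\ast$-algebra of the hull. In two dimensions this image is the group $\FG$ \cite{vE94,BBG06}. The computation of these $K$-groups led to the spectral sequences of Forrest and Hunton \cite{FH99} and of Savinien and Bellissard \cite{SB07}. The last paper is the starting point of the present one, which asks whether the labels so computed are attained.

\vspace{.1cm}

In one dimension much is known. Avila, Bochi and Damanik proved that generic continuous potentials have Cantor spectrum with all gaps open, for a large class of strictly ergodic systems \cite{ABD09,ABD12}. Theorem \ref{thm-main} is a planar counterpart of their result for Cantor systems. Avila and Damanik recently treated generic potentials in $\ell^\infty(\ZM)$ \cite{AD26}. These works rely on $SL(2,\RM)$ transfer matrices.

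\vspace{.1cm}

In higher dimension, periodic operators tend to have few gaps \cite{Pa08,HJ18}. Cantor spectrum has been obtained for separable potentials \cite{DFG19,HLQZ25}, and by Kachkovskiy, Parnovski and Shterenberg for generic monotone quasiperiodic potentials at small hopping, with all gaps open \cite{KPS26}. Phillips proved that the crossed product of a free minimal $\ZM^d$-action on a Cantor set has real rank zero \cite{Ph05}. So gaps can be opened by small perturbations in the $C^\ast$-algebra, but these involve hopping terms of uncontrolled range. Here only the potential is changed.

\vspace{.1cm}

The method comes from the theory of disordered conductors. Absorbing channels with adjustable voltages are B\"uttiker's probes \cite{Bu86}, and the decay of conductance in the plane was predicted in \cite{AALR79}. The closest earlier work is the preprint \cite{OAI26} on pure point spectrum for the planar Anderson model with uniform disorder. From it we take the language of ports, their Dirichlet energy, the fact that a mean zero closure of one port lowers this energy, and the plan of first bounding the energy and then forcing it to zero. Closure with a common phase, and the use of resonances to work with bounded potentials, also appear there. Sabot has studied Cauchy potentials through a Brownian interpolation \cite{Sa26}. No theorem of these papers is used below. Lemmas \ref{lem-shift} and \ref{lem-gain} are what allow an arbitrary background and lead to a true spectral gap.

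\section{A Mathematical Reminder}

\subsection{Tilings and their Hamiltonians}

We follow the terminology of \cite{SB07}. The transversal $\Xi$ is the Cantor set of tilings in the hull of $\Tt$ with a puncture at the origin. The set of punctures of $\omega\in\Xi$ is written $\Ll_\omega$.

\begin{defini}
\label{def-ham}
A {\rm real Hamiltonian of finite range} is a family of symmetric operators on $\ell^2(\Ll_\omega)$, $\omega\in\Xi$, with entries $H_\omega(x,y)=h(\omega-x,y-x)$. Here $h$ is real, continuous and compactly supported on $\{(\omega,y):y\in\Ll_\omega\}$. A function $V\in C(\Xi,\RM)$ acts as multiplication by $V(\omega-x)$.
\end{defini}

By minimality the spectrum does not depend on $\omega$. An invariant probability $\mathbf m$ on $\Xi$ gives a faithful trace $\mathbf t(A)=\int A_\omega(0,0)\,d\mathbf m$. The integrated density of states $\mathcal N(E)=\mathbf t(H\le E)$ is the trace of the spectral projection, and the support of $d\mathcal N$ is the spectrum. The {\it label} of a gap is the value of $\mathcal N$ on it.

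Patch frequencies are uniform exactly when $\mathbf m$ is unique, and then $\FG=\mathbf m(C(\Xi,\ZM))$. The planar gap labeling theorem \cite{vE94,BBG06} states that every label lies in $\FG$.

\subsection{Markers}
\label{ssec-markers}

For large $L$ there is a clopen set $O\subset\Xi$ such that, for every $\omega$, the set of {\it markers} $\{x:\omega-x\in O\}$ is $L$-separated and $2L$-dense. Indeed, by aperiodicity $\Xi$ has a finite partition into clopen sets without return vectors shorter than $10L$. Go through these sets in order, and accept a puncture if no accepted one lies within distance $L$. The same greedy procedure colors the markers, in a locally constant way, so that markers within distance $10L$ have different colors. The number of colors is independent of $L$.

\subsection{Conventions}

In sections \ref{sec-net} and \ref{sec-gap}, $\Gamma$ and $H$ are as in theorem \ref{thm-gap} and $\Gamma$ is {\it finite}. This is enough: an infinite $\Gamma$ is exhausted by finite sets, and a pointwise limit of the potentials satisfies $\|(H+W)\psi\|\ge\gamma\|\psi\|$. The constants $C$, and those implied by $\lesssim$, may depend on $D$ but never otherwise on $\Gamma$ or $H$. The Hilbert--Schmidt and trace norms are $\|\cdot\|_2$ and $\|\cdot\|_1$.

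Fix a smooth $\chi\ge0$ supported in $[-1,1]^2$ with $\sum_{k\in\ZM^2}\chi(x-k)^2=1$, and put $\chi_{l,z}(x)=\chi((x-z)/l)$. The standard estimates used below are stated in the appendix.

\section{Scattering Networks}
\label{sec-net}

\subsection{Ports and conductances}

A {\it state} is a function $w:\Gamma\to\CM$ with $a_x=\Im w_x>0$. Put $G=(H+w)^{-1}$ and $A={\rm diag}(a_x)$. Each $a_x$ may be split into finitely many positive summands $a_p$, the {\it strengths} of {\it ports} $p$ located at $x$. Functions of position are evaluated on a port at its site. Unless a splitting is specified, each site is one port. Define
\[
K_{pq}=-2i\sqrt{a_pa_q}\,G_{pq}\,,\qquad S=1+K\,,\qquad c_{pq}=|K_{pq}|^2 .
\]
Since $G^T=G$ and $G-G^\ast=-2iGAG^\ast$, the matrix $S$ is symmetric and unitary. Set
\[
m^{(j)}_p=\sum_qc_{pq}|p-q|^j ,\qquad m_p=m_p^{(0)},\qquad e_p=m_p^{(2)} .
\]
We call $m_p$ the {\it flux} and $e_p$ the {\it energy} of $p$. By unitarity $m_p=-2\Re K_{pp}=-4a_p\Im G_{pp}\le4$. For real functions $g,h$ set
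\[
e_p(g)=\sum_qc_{pq}(g_q-g_p)^2,\qquad I_p(g)=\sum_qc_{pq}(g_q-g_p),
\]
\begin{equation}
\label{eq-Q}
Q(g,h)=\frac12\sum_{p,q}c_{pq}(g_p-g_q)(h_p-h_q)=\Tr(gh)-\Tr(gShS^\ast).
\end{equation}
Write $Q(g)=Q(g,g)$, and $\Qq=Q(x_1)+Q(x_2)$ for the two coordinates. All these quantities are additive under splitting of ports. A set $U$ as a subscript means a sum over $U$, and $c(y,U)=\sum_{p\in U}c_{yp}$.

For a symmetric kernel $\Phi$ vanishing on the diagonal put $O_\Phi=\frac12\sum c_{pq}\Phi(p,q)$. If $\Phi=\sum_jg_j\otimes h_j$, then
\begin{equation}
\label{eq-tensor}
O_\Phi=-\frac12\sum_jQ(g_j,h_j).
\end{equation}
For $x\in\RM^2$ let $\Phi_x(y,z)=\Phi(y,z)-\Phi(y,x)-\Phi(x,z)$. The matrix $|S_{pq}|^2$ is doubly stochastic, so
\begin{equation}
\label{eq-O}
O_\Phi=\sum_p\Phi(p,x)+\frac12\sum_{p,q}|S_{pq}|^2\,\Phi_x(p,q).
\end{equation}
A {\it move} is a change of state, possibly random. The symbol $\Delta$ denotes the resulting change in a quantity.

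\subsection{Halving a port}
\label{ssec-halving}

The energy comparison in the next lemma is that of \cite{OAI26}, here with a two-valued law.

\begin{lemma}
\label{lem-halving}
Let $p$ be a port at the site $x$. There is a random move, the {\rm halving} of $p$, which divides $a_p$ by $2$, changes $\Re w_x$ by at most $2a_p/\sqrt{m_p}$, and satisfies $\EM\Delta G=0$. For some $0\le v\le8/m_p$,
\[
\EM\Delta Q(g,h)=-v\,I_p(g)I_p(h),\qquad
\EM\Delta O_\Phi=\frac v2\sum_{y,z}c_{py}c_{pz}\Phi_x(y,z),
\]
\[
|\Delta Q(g,h)|\lesssim\sqrt{e_p(g)e_p(h)/m_p}\,,\qquad\sum_y|\Delta m_y|\lesssim\sqrt{m_p}\,.
\]
The {\rm plain halving}, which divides $a_p$ by $2$ and leaves $\Re w$ unchanged, satisfies $|\Delta Q(g)|\lesssim e_p(g)$ and $\sum_y|\Delta m_y|\lesssim m_p$.
\end{lemma}

\proof Put $u=G_{xx}$, $\varrho=-\Im u$ and $b=a_p/2$. Then $m_p=8b\varrho$ and $\varrho\ge2b|u|^2$. Adding $t-ib$ to $w_x$ gives $\Delta G_{yz}=-\tau G_{yx}G_{xz}$, where $1/\tau=u+1/(t-ib)$. For $t=\pm\sqrt{b/\varrho-b^2}$ one finds
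\[
1/\tau=\Re u\pm\sqrt{\varrho/b-\varrho^2}\,.
\]
The product of these two real numbers is $|u|^2-\varrho/b\le-\varrho/2b$. So they have opposite signs and $|\tau|\le4\sqrt{b/\varrho}$. Choose their probabilities so that $\EM\tau=0$.

For ports $y,z\ne p$ we have $\Delta S_{yz}=\beta K_{yp}K_{pz}$ with $\beta=-i\tau/2a_p$ and $|\beta|^2\le8/m_p$. The assertions follow, with $v=\EM|\beta|^2$, from \eqref{eq-O}, from \eqref{eq-Q} with $g_x=h_x=0$, and from $m_y=-4a_y\Im G_{yy}$. For $t=0$ the same formulas hold with $|\beta|\le1$. \qed

\subsection{A common shift on a square}
\label{ssec-shift}

A halving needs a large real potential when $m_p$ is of order $a_p^2$. Such ports have to be treated collectively. Let $0<\alpha\le10^{-6}$, let $a$ be small in terms of $\alpha$ and $D$, and put
\begin{equation}
\label{eq-par}
\Theta=a^{-\alpha},\qquad b=a/\Theta,\qquad r=\Theta^{100},\qquad\Ee=\Theta^{20}r^2 .
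\end{equation}

\begin{lemma}
\label{lem-shift}
Let $B$ be a square of side $r$, and $B^+$ the concentric square of side $3r$. Assume that each site of $B^+$ carries a {\rm floor} port of strength $b$. Let $U$ consist of one {\rm collar} port of strength $a/r$ at each site of $B^+$, and of one further port at each site of $B$, with strength at most $2a$ and flux at most $a^{1.99}$. Assume that
\begin{equation}
\label{eq-quiet}
e_{B^+}\le\Ee\,,\qquad\text{the floor ports of $B^+$ have total flux at most $a^{0.4}$.}
\end{equation}
Then there is a random move replacing $ia_p$ by $\zeta a_p$ for all $p\in U$, such that
\begin{enumerate}[(i)]
\item $|\Re\zeta|\le1/a\Theta$, \ $0<\Im\zeta\le2a^{-0.2}$ \ and \ $\EM(\Im\zeta)^2\le a^{1/2}$;
\item $|\EM\Delta Q(g)|\le\Theta^{-25}r^2$ and $\EM|\Delta Q(g)|^2\le a^{-1.9}$ for every $1$-Lipschitz $g$;
\item $|\Delta m_F|\lesssim r^2$ and $|\EM\Delta m_F|\le a^{0.9}$ for every set $F$ of ports disjoint from $U$.
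\end{enumerate}
\end{lemma}

\proof Let $\zeta$ be the point where a Brownian motion started at $i$ leaves the domain
\[
\Im\zeta>a^{1.8}(1+|\zeta|^2),\qquad|\zeta|<1/a\Theta .
\]
If $\zeta$ lies on the arc $|\zeta|=1/a\Theta$, the move does nothing. Otherwise it makes the replacement. Comparison with the harmonic measure of a half-disk gives
\begin{equation}
\label{eq-harm}
\PM(|\zeta|\ge t)\lesssim1/t\,,\qquad\EM\bigl[1_{\rm arc}\,|\zeta|^2/\Im\zeta\bigr]\lesssim1 .
\end{equation}
The first bound implies (i).

A superscript $\zeta$ refers to the state after replacement, also when $\zeta$ is on the arc. Below, $y$ and $z$ run over the ports outside $U$. Let $s(x)$ be the total strength of $U$ at $x$, and let $\Psi^\zeta$ be the matrix with columns $\Psi_y^\zeta=\sqrt{a_y}\,s^{1/2}G^\zeta\delta_y$. Then
\[
c^\zeta(y,U)=4\Im\zeta\,\|\Psi^\zeta_y\|^2,\qquad
T:=(S^\zeta_{yz}-S_{yz})=2i(\zeta-i)(\Psi^\zeta)^T\Psi .
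\]
The matrix $T$ is bounded and holomorphic in $\zeta$, and $S^\zeta$ is unitary. Therefore
\begin{equation}
\label{eq-mart}
\EM T=0,\qquad\EM\sum_z|T_{yz}|^2+\EM\,c^\zeta(y,U)=c(y,U).
\end{equation}
Since $\|T\|\le2$ and $T$ has rank $O(r^2)$, (iii) follows from \eqref{eq-harm} and \eqref{eq-mart}.

It remains to prove (ii). Let $x_0$ be the center of $B$, assume $g(x_0)=0$, and put $d_y=r+|y-x_0|$. With $F_0$ the set of floor ports in $B^+$, the hypotheses give
\[
m_U\lesssim a^{0.4},\qquad\sum_yd_y^2\,c(y,U\cup F_0)\lesssim\Ee .
\]
Setting $g=0$ on $U$ changes $Q^\zeta(g)$ by at most $C(r\sum_yd_yc^\zeta(y,U)+r^2m_U^\zeta)$. Off the arc the mean of $m_U^\zeta$ is at most $2a^{-0.2}m_U$, because $\Im G^\zeta$ is harmonic. So, by \eqref{eq-mart} and Cauchy--Schwarz, this change has mean at most $1$ and second moment $O(r^{10})$, both before and after the move. We may thus assume $g=0$ on $U$.

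By \eqref{eq-Q}, $|\Delta Q(g)|\le2\|gTg\|_1\lesssim|\zeta-i|\,\|\Psi^\zeta d\|_2\,\|\Psi d\|_2$. Since $|\zeta-i|^2\lesssim a^{-1.8}\Im\zeta$, \eqref{eq-mart} gives $\EM|\Delta Q(g)|^2\lesssim a^{-1.8}\Ee^2$, which is enough. Also, since $\EM T=0$,
\begin{equation}
\label{eq-two}
|\EM\Delta Q(g)|\le\EM\sum_{y,z}d_yd_z|T_{yz}|^2+2\,\EM\bigl[1_{\rm arc}\|gTg\|_1\bigr].
\end{equation}

Call $y$ near if $d_y\le a^{-0.95}$, and far otherwise. A collar port has $\Theta/r$ times the strength of a floor port, and the other ports of $U$ have flux at most $a^{1.99}$. Hence $\sum_{\rm near}d_y^2c(y,U)\lesssim\Theta\Ee/r$. By \eqref{eq-mart} and Cauchy--Schwarz, pairs containing a near port contribute $O(\sqrt{\Theta/r}\,\Ee)$ to the first term of \eqref{eq-two}. Pairs of far ports contribute at most
\[
C\,\EM\bigl[|\zeta-i|^2\|\Psi^\zeta d\|_2^2\bigr]\sum_{z\ \rm far}c(z,U)\lesssim a^{-1.8}\Ee\cdot a^{1.9}\Ee\le1 .
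\]

Now let $\zeta$ be on the arc. Take $0\le f\le1$ with $|\nabla f|\lesssim1/r$, equal to $1$ on $B$ and supported in $B^+$ at distance $2$ from its boundary. For $y$ outside $B^+$ and $\psi=\sqrt{a_y}\,G\delta_y$,
\[
\sqrt{a_y}\,G^\zeta\delta_y=(1-f)\psi+G^\zeta\bigl([H,f]\psi-(\zeta-i)s(1-f)\psi\bigr).
\]
We have $\|s^{1/2}G^\zeta s^{1/2}\|\le1/\Im\zeta$, and $s\ge a/r$ on $B^+$ with equality outside $B$. It follows that
\[
\|\Psi^\zeta_y\|\lesssim\frac{|\zeta|}{\Im\zeta}\,\Theta\sqrt{a/r}\;\|1_{B^+}\psi\|
\lesssim\frac{|\zeta|}{\Im\zeta}\Bigl(\frac{\Theta^3}r\,c(y,F_0)\Bigr)^{1/2}.
\]
For $y$ inside $B^+$ the resolvent identity gives $\|\Psi_y^\zeta\|\lesssim(|\zeta|/\Im\zeta)\|\Psi_y\|$, and these ports satisfy $\sum d_y^2\|\Psi_y\|^2\lesssim r^2a^{0.4}$. By \eqref{eq-harm} the second term of \eqref{eq-two} is therefore $O(\Theta^{3/2}r^{-1/2}\Ee)=O(\Theta^{-28}r^2)$. \qed

\subsection{Analytic moves}
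\label{ssec-analytic}

Let $\varphi:\Gamma\to\CM$ be supported in a set $U$, with $|\varphi|\le1/4$. The {\it analytic move} defined by $\varphi$ replaces $w_x$ by $w_x+\theta\varphi_xa_x$, where $\theta$ is uniform on the unit circle. For $k=1,2$ put
\[
N_k=[K,x_k],\qquad M_k=N_kS^\ast=Sx_kS^\ast-x_k,\qquad
\Bb(\tau)=-\sum_k\Tr(\tau M_k\bar\tau M_k^T).
\]

\begin{lemma}
\label{lem-analytic}
An analytic move has the following properties.
\begin{enumerate}[(i)]
\item $|\Delta Q(g,h)|\lesssim\sqrt{e_U(g)e_U(h)}$ and $\sum_y|\Delta m_y|\lesssim m_U$.
\item $\EM\Delta\Qq=\sum_{n\ge1}4^{-n}\Bb\bigl(\varphi(K\varphi)^{n-1}\bigr)$.
\item Let $U\subset B(x,l)$ and $\mu_j=m_U^{(j)}+l^jm_U$. If $|\Phi_x(y,z)|\le|y-x||z-x|(|y-x|+|z-x|)^{p-2}$, then $|\EM\Delta O_\Phi|\le C_p(l+\mu_1)\mu_{p-1}$.
\end{enumerate}
\end{lemma}

\proof We have $\Delta G=-GA^{1/2}\tau A^{1/2}G$ with $\tau=\theta\varphi(1+\frac i2\theta K\varphi)^{-1}$. This matrix is supported in $U\times U$, has norm at most $1$, and has mean zero. The flux bound follows.

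Put $J=i[H,g]$. Direct computation gives
\[
[K,g]=2A^{1/2}GJGA^{1/2},\qquad[K,g]S^\ast=2A^{1/2}GJG^\ast A^{1/2}.
\]
Since $G^\ast AG=-\Im G$, this yields the Kubo formula
\[
Q(g)=2\Tr(J\,\Im G\;J\,\Im G)=\Tr(JGJ\bar G)-\Re\Tr(JGJG).
\]
Expand the first expression in $\Delta G$. Each term of $\Delta Q(g)$ contains two factors among $[K,g]$, $[K,g]S^\ast$ and their conjugates, each next to $\tau$ or $\bar\tau$. So $|\Delta Q(g)|\lesssim e_U(g)$, and (i) follows by polarization.

In the second expression the last trace is holomorphic in $\theta$. Hence $\EM\Delta Q(g)=\EM\Tr(J\,\Delta G\,J\,\overline{\Delta G})$. Using $J^T=-J$ we get $\EM\Delta\Qq=\frac14\EM\Bb(\tau)$, which is (ii).

For (iii) use \eqref{eq-O}. If $y,z\notin U$ then $\EM\Delta|S_{yz}|^2=\EM|\Delta S_{yz}|^2\lesssim c(y,U)c(z,U)$. If $z\notin U$ then $\sum_{y\in U}\bigl|\Delta|S_{yz}|^2\bigr|\lesssim c(z,U)$. The corresponding sum over $U\times U$ is $O(m_U)$. \qed

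\begin{lemma}
\label{lem-gain}
For all $P\ge1$ and $0<s\le1/4$ there are $R\ge1$ and $c>0$ with the following property. Given $\xi>0$ and $z\in\RM^2$, put $q(z)=\xi^{-2}\sum_{|x-z|\le\xi}e_x$. Call $z$ {\rm good} if
\[
q(z)\le P\qquad\text{and}\qquad
\sum_{|x-z|\le R\xi}\frac{m_x+\xi^{-4}m^{(4)}_x}{(1+|x-z|/\xi)^3}\le P\,q(z).
\]
If $z$ is good, some analytic move with $|\varphi|\le s$, supported in $B(z,R\xi)$, has $\EM\Delta\Qq\le-c\,\xi^2q(z)$.
\end{lemma}

\proof The density of $\Gamma$ will not be used, so take $\xi=1$ and $z=0$. Suppose the statement fails for $(R,c)=(j,1/j)$, $j=1,2,\dots$ Take limits of the counterexamples along an ultrafilter.

Regard $N_{xy}=K_{xy}(y-x)$ and $M_{xy}$ as vectors in $\CM^2$, with the bilinear dot product. Write $M=N+Z$ with $Z=NK^\ast$. Since $M$ is Hermitian and $N$ is antisymmetric, the entrywise real part of $M$ is $Y=(Z+Z^T)/2$, and
\begin{equation}
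\label{eq-MM}
|M_{xy}|^2=2\,Y_{xy}\cdot M_{xy}-M_{xy}\cdot M_{xy}\,.
\end{equation}
By unitarity $\sum_{|x|\le1}\sum_y|M_{xy}|^2=q$. The fourth moments show that the terms with $|y|>t^2$ contribute $O(q/t^2)$: split the middle index of $NS^\ast$ at radius $t$. So a contradiction follows once we prove
\begin{equation}
\label{eq-goal}
\sum_{x,y\in B}|M_{xy}|^2=o(q)\qquad\text{for every fixed ball $B$.}
\end{equation}
Assume first that $\lim q>0$.

\vspace{.1cm}
\noindent {\it The limit.} Give $x$ the mass $\pi_x=m_x+m_x^{(4)}$, and let $\pi$ be the resulting Loeb measure, which is finite on balls. Let $\kappa$ and $\mu$ be the weak $L^2(\pi\otimes\pi)$ limits of $K_{xy}/\sqrt{\pi_x\pi_y}$ and $M_{xy}/\sqrt{\pi_x\pi_y}$. The rows $\kappa(x,\cdot)(1+|\cdot-x|)$ are bounded in $L^2$.

On a ball $K$ has bounded Hilbert--Schmidt norm. Its singular vectors with singular value at least $\eta$ are bounded pointwise by $\sqrt{\pi_x}/\eta$. So $K$ is approximated in norm by kernels of bounded rank built from bounded functions. Consequently $Z$, normalized in the same way, converges in Hilbert--Schmidt norm on balls to the bounded kernel
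\[
Z(x,y)=\int\kappa(x,v)(v-x)\overline{\kappa(y,v)}\,d\pi(v),
\]
and $\mu(x,y)=\kappa(x,y)(y-x)+Z(x,y)$. For the same reason $b_n(\varphi)=\lim\Bb(\varphi(K\varphi)^{n-1})$ is, for $n\ge2$, given by the corresponding integral of $\kappa$ and $\mu$. Here $\varphi$ is any bounded sequence of functions with bounded support. By lemma \ref{lem-analytic} (ii), applied to small multiples of $\varphi$,
\begin{equation}
\label{eq-first}
\text{the first nonzero term of the sequence $b_1(\varphi),b_2(\varphi),\dots$ is positive.}
\end{equation}
The rows of $\kappa$ lie in a separable space. So for any $\eta>0$, outside a set of measure $\eta$, a ball splits into finitely many {\it classes} $E$ such that $Z$ varies by at most $\eta$ on $E\times E$. Note that $Z(x,x)$ is real.

\vspace{.1cm}
\noindent {\it The form $b_1$ vanishes.} By \eqref{eq-first} the Hermitian form $b_1(\varphi)=-\lim\sum\varphi_x\bar\varphi_yM_{xy}\cdot M_{xy}$ is nonnegative. Cut a bounded set $E$ by the $k$ classes and the exceptional set, and then by a grid of mesh $\delta$. For each piece $F$ put $n_F=\lim\sum_{F\times F}|N_{xy}|^2$. If $\nu$ is the limit of the measures $\sum c_{xy}\delta_{(x,y)}$ on the product of two balls, then
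\[
\sum_F\sqrt{n_F}\lesssim\sqrt{k+1}\;\nu\{0<|x-y|\le2\delta\}^{1/2}\longrightarrow0\qquad(\delta\to0).
\]
For $x\in F$, expanding $M=N+Z$ gives
\[
b_1(1_F)+|Z(x,x)|^2\pi(F)^2\lesssim\eta\,\pi(F)^2+\pi(F)\sqrt{n_F}+n_F ,
\]
with $1$ in place of $\eta$ in the exceptional set. Sum the square roots over $F$, then let $\delta\to0$ and $\eta\to0$. Since $\sqrt{b_1}$ is a seminorm, $b_1(1_E)=0$ and $Z(x,x)=0$ almost everywhere.

So $b_1=0$. By \eqref{eq-MM}, for all bounded $E,E'$,
\begin{equation}
\label{eq-rect}
\int_{E\times E'}|\mu|^2\le\lim\sum_{E\times E'}|M_{xy}|^2=2\int_{E\times E'}Y\cdot\mu\,.
\end{equation}
Hence $|\mu|\le2|Y|$. In particular $\mu$ is bounded, and it is $O(\eta)$ on pairs of points in one class.

\vspace{.1cm}
\noindent {\it The forms $b_2$ and $b_3$.} For a finite partition of a ball let $\phi=\sum_F\omega_F1_F/\sqrt{\pi(F)}$, with independent standard complex Gaussians $\omega_F$. As the partition is refined, Wick's formula gives for $n=2,3$
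\[
\EM\,b_n(\phi)\longrightarrow-\sum_{\sigma\in\mathfrak S_n}\int\mu(x_1,x_{\sigma1})\cdot\mu(x_n,x_{\sigma n})
\prod_{i<n}\kappa(x_i,x_{i+1})\overline{\kappa(x_{\sigma i},x_{\sigma(i+1)})}\;d\pi^{\otimes n},
\]
where $\mu(x,x)$ is read as $0$. To justify the limit, note that $\mu$ and the rows of $\kappa$ are bounded. By Cauchy--Schwarz, $\kappa$ may then be replaced by a bounded truncation with an error that is small uniformly in the partition. Terms evaluating $\mu$ inside one class tend to zero, and the others converge by $L^2$ martingale convergence.

For $n=2$ the limit is $-\int|\kappa|^2|\mu|^2$. Since $b_2\ge0$ by \eqref{eq-first}, we get $\kappa\mu=0$ and $\EM b_2(\phi)\to0$. Let $\varphi$ be a simple function of $L^2$ norm one. For finer partitions $\phi=\omega\varphi+\phi'$, with a standard Gaussian $\omega$ independent of $\phi'$. Given $\phi'$, $b_2(\phi)$ is a nonnegative polynomial of degree $4$ in $\omega,\bar\omega$, whose coefficient of $|\omega|^4$ is $b_2(\varphi)$. All norms on such polynomials are equivalent, so $b_2(\varphi)\lesssim\EM b_2(\phi)$. Thus $b_2$ vanishes on simple functions, and $b_3\ge0$ on them.

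For $n=3$, since $\kappa\mu=0$, only the permutation reversing the order contributes. The limit is $-\int|\kappa(x,v)\kappa(v,y)\mu(x,y)|^2$, which must vanish. So $\mu=0$ wherever $\kappa$ or $Z$ is nonzero. Hence $\mu=0$, and \eqref{eq-rect} gives \eqref{eq-goal}.

\vspace{.1cm}
\noindent {\it The case $q\to0$.} On balls, $K$, $N$ and $M$ have Hilbert--Schmidt norm $O(\sqrt q)$, and $Z$ has norm $O(q)$. The terms $n\ge2$ in lemma \ref{lem-analytic} (ii) are $O(q^2)$. The argument for $b_1$ then applies to $\lim q^{-1}\Bb(\varphi)$, with $Z=0$, and shows that this form vanishes. Now \eqref{eq-MM} gives \eqref{eq-goal}. \qed

\section{Proof of theorem \ref{thm-gap}}
\label{sec-gap}

The proof is divided into two theorems. The first produces states of arbitrarily small absorption whose energy per unit area is bounded. The second makes the flux nearly vanish. In both, $\Theta=a^{-\alpha}$ with $\alpha=10^{-6}$, and $\xi_0=\Theta^{0.6}/a$.

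\begin{theo}
\label{thm-bounded}
Given $D$ and $\varepsilon$, there are $\sigma$ and a sequence of numbers $a\to0$ such that, for each $a$ in the sequence, every $H$ has a state with $|\Re w|\le\varepsilon/3$ and
\begin{enumerate}[(i)]
\item $a/\Theta\le a_x\le a^{0.7}$;
\item $\sum_{x\in B}a_x^2\lesssim\Theta^{-0.4}$ for every square $B$ of side $\Theta^{0.8}/a$;
\item $e_B\le\sigma\xi_0^2$ for every square $B$ of side $\xi_0$;
\item $|G_{xy}|\le a^{-2}\exp(-a\Theta^{-1/2}|x-y|)$.
\end{enumerate}
\end{theo}

\begin{theo}
\label{thm-flux}
Given $D,\varepsilon,\sigma$, there are $C_1$ and $0<\delta<\alpha$ such that the following holds for all small $a$. Put $\xi_\ast=\Theta^{0.7}/a$, $L=a^{-\delta}\xi_\ast$ and $\rho=a^{-\delta/1000}\xi_\ast$. A state satisfying (i)--(iv) can be changed, moving $\Re w$ by at most $\varepsilon/3$, into a state with $a^{C_1}\le a_x\le a^{1/2}$ such that
\[
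m_B\le Ca^{-\delta/100}\ \text{ for every square $B$ of side $L$},\qquad
\sup_x\sum_{|y-x|>\rho}|K_{xy}|\le a .
\]
The constant $C$ depends only on $D$ and $\sigma$.
\end{theo}

\subsection{Proof of theorem \ref{thm-bounded}}

For the moment $\alpha\le10^{-6}$ is arbitrary. We use the notation \eqref{eq-par} and put $\ell=b^{-1-5\alpha}$, so that $\Theta^6\le a\ell\le\Theta^7$. Every site will carry a floor port of strength $b$, which is not modified. The rest of its absorption is its {\it excess}. By the Combes--Thomas estimate, conductances between sites at distance more than $\Theta^2/a$ are negligible, meaning that they contribute less than any power of $a$.

The {\it density} of a quantity is its largest sum over a square of side $\ell$, divided by $\ell^2$. For the energy a more precise average is needed:
\[
\sigma_l(w)=\sup_z\frac1{2l^2}\sum_x\chi_{l,z}(x)^2e_x\,.
\]
Averaging over $z$ gives
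\begin{equation}
\label{eq-avg}
\sigma_{l'}\le(1+Cl/l')\,\sigma_l\qquad(l'\ge l).
\end{equation}
Let $g_z=\chi_{\ell,z}\cdot l\,(e^{ix_1/l},e^{ix_2/l})$ with $l=\Theta^4/a$ and $z\in(\ell/\Theta)\ZM^2$. For $|x-y|\le\Theta^2/a$,
\[
|g_z(x)-g_z(y)|^2=\bigl(\chi_{\ell,z}(x)^2+O(\Theta^{-2})\bigr)|x-y|^2 .
\]
So, summing $Q$ over the four real components of $g_z$,
\begin{equation}
\label{eq-test}
\sup_zQ(g_z)=\bigl(1+O(\Theta^{-1})\bigr)\,\ell^2\sigma_\ell(w)
\end{equation}
up to a negligible error.

Both lemmas below use the following {\it selection}. The plane is cut into squares of side $\ell$, which are treated one after another. In each, a random sequence of moves is made. Finitely many quantities located within distance $10\ell$ are monitored. The change of each is the sum of the conditional means of its increments, called the drift, and of a martingale. Kolmogorov's inequality provides an outcome in which all these martingales stay small, and we fix one. A given quantity is monitored for boundedly many squares. The other squares change it by a negligible total amount.

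\begin{lemma}
\label{lem-remove}
Assume $\sigma_\ell(w)\le\sigma$ with $\sigma\ge1$. Assume that the excesses are at most $a^{0.7}$, that their squares have density at most $\upsilon$, and that the floor flux has density at most $\nu$. Then, moving $\Re w$ by at most $1/\Theta$, one can reach a state with $b\le a_x\le2b$, with flux density $O(\nu+a^{0.8})$, and with
\[
\sigma_\ell\le(1+C/\Theta)\,\sigma',\qquad\sigma'=\sigma+\Theta^9\upsilon/a^2 .
\]
\end{lemma}

\proof In each square make $\lceil\log_2(1/b)\rceil$ sweeps. A sweep halves the excess port of every site once, always taking next a remaining site of least energy. Use the random halving if $m_p\ge\Theta^4a_p^2$, and the plain one otherwise. Monitor the $Q(g_z)$ and the floor flux of the squares.

By lemma \ref{lem-halving}, random halvings contribute a nonpositive drift to $Q(g_z)$ and none to the floor flux. A plain halving changes them by $O(\Theta^8a_p^2/a^2)$ and $O(\Theta^4a_p^2)$. These sum to acceptable amounts.

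Stop when some $Q(g_z)$ has increased by more than its possible drift plus $\sigma'\ell^2/\Theta$. Until then the square has energy $O(\sigma'\ell^2)$. By the choice of order, the energies of the halved ports sum to $O(\sigma'\ell^2\log^2a)$. A random halving has variance $O(e_p^2/m_p)=O(\Theta^4a^{-2}e_p)$. So each of the $O(\Theta^2)$ martingales exceeds $\sigma'\ell^2/\Theta$ with probability $O(\Theta^{-5})$. The flux martingales have variance $O(\ell^2|\log a|)$, far below $(a^{0.8}\ell^2)^2$. Selection and \eqref{eq-test} finish the proof. \qed

Call a family of $1$-Lipschitz functions {\it admissible} if their supports have diameter at most $3\ell$ and each square of side $\ell$ meets at most $\Theta^{50}$ of them.

\begin{lemma}
\label{lem-thin}
Assume $a\le a_x\le2a$ and $\sigma_\ell(w)\le\sigma$ with $1\le\sigma\le\Theta$. Assume that the floor flux has density $\nu\le a^{1/2}$. Fix an admissible family. Then, moving $\Re w$ by $O(1/\Theta)$, one can reach a state in which
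\begin{enumerate}[(i)]
\item the excesses are at most $a^{0.7}$, and their squares have density at most $\Theta^{-4}\ell^{-2}$;
\item $\sigma_\ell\le(1+C/\Theta)\sigma$, and the floor flux has density $O(\nu+a^{0.8})$;
\item $Q(g)$ has increased by at most $\Theta^{-10}a^{-2}$, for each $g$ in the family;
\item $Q(g,h)$ has changed by at most $\Theta^{-10}a^{-2}$, for $g,h$ in the family whose supports are at distance at least $1/a$.
\end{enumerate}
\end{lemma}

\proof Add suitable multiples of the components of the $g_z$ to the family. Cut the plane into small squares $B$ of side $r$, each assigned to the large square containing its center. Split the excess at each site into nine collar ports, one for each $B^+$ containing it, and one {\it main} port.

In a large square proceed as follows. As long as an untreated $B$ satisfies \eqref{eq-quiet}, pick one. If it has a main port of flux greater than $a^{1.99}$, halve that port. Otherwise apply lemma \ref{lem-shift} to its main and collar ports and declare it treated. Since $m_p\le4a_p/b$, each port is halved $O(|\log a|)$ times. So $\Re w$ moves by $O(1/\Theta)$.

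The common shifts contribute a total drift $O(\Theta^{-25}\ell^2)=O(\Theta^{-11}a^{-2})$ to each $Q(g,h)$. Halvings contribute a nonpositive drift to $Q(g)$. For $g,h$ as in (iv), one of them, say $h$, vanishes within distance $1/2a$ of the halved port. Then $|I_p(h)|\le2ae_p$ and $|I_p(g)|\le\sqrt{m_pe_p}$. So the drift of one halving is $O(a^{0.005}\Ee^{3/2})$, and the total is far below $\Theta^{-11}a^{-2}$.

The total variance of $Q(g,h)$ is $O(\ell^2|\log a|\,\Ee^2a^{-1.99})\le a^{-3.995}$. The floor flux of a square has drift $O(a^{0.9}\ell^2)$ and variance $O(r^2\ell^2)$. The squared strengths left by lemma \ref{lem-shift} have expected sum $O(a^{2.5}\ell^2)$. Selection therefore gives (ii)--(iv), at the end of the treatment of each large square. It also bounds the treated ports as required in (i).

When the procedure ends in a large square, every untreated $B$ violates \eqref{eq-quiet}. By (ii) their proportion is $O(\sigma\Theta^{-20}+a^{0.1}r^2)=O(\Theta^{-19})$. Their main and collar ports contribute $O(\Theta^{-19}a^2\ell^2)=O(\Theta^{-5})$ to the sum of squares. This proves (i). \qed

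\noindent {\bf Proof of theorem \ref{thm-bounded}.} Start from $w=ia$ with $a$ small. We pass repeatedly from $a$ to $b=a/\Theta$, using \eqref{eq-avg} to pass to the new value of $\ell$. The sum of all the numbers $1/\Theta$ is as small as desired. It controls both $\Re w$ and the product of the factors $1+C/\Theta$. In each step the flux density goes from $\nu$ to at most $C(\nu/\Theta+a^{0.8})$, so it eventually stays below $a^{1/2}$.

First take $\alpha=10^{-10}$ and use only lemma \ref{lem-remove}, with $\upsilon\lesssim a^2$. Each step adds $O(\Theta^9)$ to the bound on $\sigma_\ell$. After a number of steps depending only on $D$ and $\varepsilon$, this bound is at most $a^{-10^{-9}}$.

Next take $\alpha=10^{-8}$ and use lemma \ref{lem-thin} followed by lemma \ref{lem-remove}. Now $\Theta^9\upsilon/a^2\le\Theta^{-7}$. So the bound on $\sigma_\ell$ stays below a constant through any number of steps, while $a\to0$.

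Finally take $\alpha=10^{-6}$ and use lemma \ref{lem-thin} once. Before this step the energy is bounded on average at scale $\Theta^{0.05}/a$, which is less than $\xi_0$. Put $l=\Theta^{1/2}/a$. The admissible family consists of two kinds of functions:
\begin{itemize}
\item the cones $(l-|x-z|)_+$ and $(2l-|x-z|)_+$, for $z\in(l/2)\ZM^2$;
\item for each square of a grid of mesh $\xi_0$, two functions equal to the centered coordinates on its triple and supported within distance $O(\xi_0)$.
\end{itemize}
Properties (i) and (ii) are immediate.

For nonnegative $g,h$ with disjoint supports, $Q(g,h)=-\sum c_{xy}g_xh_y$. For cones whose supports are at distance $l$ or more, this was negligible before the step. Hence afterwards, writing $B_z=B(z,l)$,
\[
\|1_{B_z}\,G\,1_{\{5l\le|x-z|\le8l\}}\|\lesssim\Theta^{-5}/b .
\]
Let $f$ be a cutoff passing from $1$ to $0$ between the radii $6l$ and $7l$. For $\psi=G\delta_y$ with $|y-z|>8l$ we have $f\psi=G[H,f]\psi$. Thus
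\[
\|1_{B_z}\psi\|\le\Theta^{-4}\max_{|z'-z|\le10l}\|1_{B_{z'}}\psi\| .
\]
Iteration gives (iv). In particular, conductances of length greater than $\xi_0$ are negligible. Property (iii) now follows from lemma \ref{lem-thin} (iii) for the functions of the second kind. \qed

\subsection{Proof of theorem \ref{thm-flux}}

We run a random process and show that it has the required outcome with positive probability. Put
\[
n=|\log a|,\quad t_\ast=50n,\quad\kappa=\frac\alpha{500},\quad\xi=\xi(t)=\xi_0e^{\kappa t},\quad
C_1=e^{110},\quad s=\frac\alpha{100C_1},\quad\rho_\ast=a^{-2C_1}.
\]
Thus $\xi(t_\ast)=\xi_\ast$. Further constants will be fixed in the order $\epsilon,\Lambda,P,\lambda,\delta,p$, all independently of $a$. The constants $R,c$ are those of lemma \ref{lem-gain} for $P$ and $s$. We require $\lambda\pi R^2\le1$ and $\delta\le\alpha/10$.

\vspace{.1cm}
\noindent {\bf The process.} For $0\le t\le t_\ast$ there are two kinds of moves.
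\begin{itemize}
\item Each site has a Poisson clock of rate $1$. When it rings, the site is halved provided that $e_x\le\xi^2m_x$ and $m_x\ge\Theta^{0.1}a_x^2$.
\item Points $z\in\RM^2$ arrive with Poisson intensity $\lambda\xi^{-2}\,dz\,dt$. If $z$ is good, the move of lemma \ref{lem-gain} is made.
\end{itemize}
A move is skipped if it involves a site already used $\lfloor C_1n\rfloor$ times. So at all times $a^{C_1}\le a_x\le\Theta^{0.01}a_x(0)$, and $\Re w$ moves by $O(n\Theta^{-0.05})$ in total.

All decisions, and the laws of the moves, are computed from the restriction of $H+w$ to the ball of radius $\rho_\ast$ around the move. By Combes--Thomas, this restriction changes the quantities near the move, and their increments, by $O(e^{-1/a})$. Such errors play no role and are omitted.

Fix $k\in L\ZM^2$. We show that the conclusion holds near $k$ with probability at least $1-a^{40C_1}$. A site is used at rate at most $2$. So, except with probability $a^{90C_1}$, no move within distance $\rho_\ast$ of $k$ is skipped.

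\vspace{.1cm}
\noindent {\bf The range.} Let $p$ be a large even integer and $\omega(x)=\exp\bigl(-\sqrt{1+|x-k|^2/\rho_\ast^2}\,\bigr)$. Put $V=\xi^{-p}O_\Phi$ with $\Phi(y,z)=\omega(y)\omega(z)|y-z|^p$. Conductances of length greater than $\rho_\ast$ are negligible. By lemmas \ref{lem-halving} and \ref{lem-analytic} (iii), a permitted move at $x$, supported in $U$, satisfies
\begin{equation}
\label{eq-moment}
|\EM\Delta V|\le C_{p,R,P}\;\omega(x)^2\bigl(\xi^{1-p}m_U^{(p-1)}+m_U\bigr).
\end{equation}
For a halving we used $m_x^{(1)}\le\xi m_x$, and the constant then depends only on $p$. The growth of $\xi$ contributes the drift $-p\kappa V$. By Young's inequality and $m_x\le4$, the total drift of $V$ is at most $C\rho_\ast^2$. Also $V(0)\lesssim\rho_\ast^2$ by (iv).

Hence $V\le a^{-60C_1}$ at all times, except with probability $a^{50C_1}$. If $p$ is large in terms of $\delta$, this gives
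\begin{equation}
\label{eq-range}
\sum_{|y-x|>\rho_t}c_{xy}|x-y|^8\le a^{10C_1}\quad\text{for }|x-k|\le\rho_\ast,\qquad\rho_t=a^{-\delta/1000}\xi(t).
\end{equation}

\vspace{.1cm}
\noindent {\bf Local energies.} For $l\ge\xi$ and $v\in l\ZM^2$ let
\[
X_{l,v}=\frac12\sum_{y,z}c_{yz}\,\chi_{l,v}(y)\chi_{l,v}(z)\,|y-z|^2=Q(g_1)+Q(g_2)-Q(g_3,g_4).
\]
Here $g_j=\chi_{l,v}\,(x-v)_j$ for $j=1,2$, $g_3=l\chi_{l,v}$ and $g_4=\chi_{l,v}|x-v|^2/l$. These functions have bounded gradients, second derivatives $O(1/l)$, and supports of bounded overlap as $v$ varies. Replacing them by their affine approximations at a point $x$ turns the right side into $\chi_{l,v}(x)^2\Qq$.

Define the {\it weight} $\mathfrak e$ of a permitted move at $x$ to be $e_x$ for a halving, and $\xi^2q(x)$ for an analytic move. Lemmas \ref{lem-halving} and \ref{lem-analytic} (i) give
\begin{equation}
\label{eq-local}
\mathfrak e\lesssim\xi^2,\qquad\sum_v|\Delta X_{l,v}|\lesssim\xi\sqrt{\mathfrak e}\,,\qquad
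\sum_v\bigl|\EM\Delta X_{l,v}-\chi_{l,v}(x)^2\,\EM\Delta\Qq\bigr|\lesssim\frac\xi l\,\mathfrak e\,.
\end{equation}
Indeed, for a halving the affine approximation changes $I_x(g_j)$ by $O(e_x/l)$ in total over $v$, while $\sum_v|I_x(g_j)|\lesssim\xi m_x$. For an analytic move, the differences between the $g_j$ and their affine approximations have total energy $e_U(\cdot)=O(\xi^2\mathfrak e/l^2)$, by the definition of a good point. The constants depend on $R$ and $P$ only for analytic moves. In both cases $\EM\Delta\Qq\le0$.

\vspace{.1cm}
\noindent {\bf A Lyapunov function.} By (iii), initially $X_{l,v}\le\sigma'l^2$ for all $l\ge\xi_0$, with $\sigma'=C\sigma+1$. Let $F$ be convex and zero on $[0,\sigma']$, with $F''\le1$, and with $F'=1$ on $[\sigma'+1,\infty)$. For $u\in L\ZM^2$ write $f=\chi_{L,u}$ and define
\[
X=X_{L,u},\qquad T=\frac1{2\xi^2}\sum_{y,z}c_{yz}f_yf_z|y-z|^4,\qquad N=\xi^2\sum_xf_x^2m_x,
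\]
\[
Y=\sum_l\Bigl(\frac l{\Lambda\xi}\Bigr)^{1/2}\sum_vf(v)^2\,l^2F(X_{l,v}/l^2).
\]
In $Y$, $l$ runs over the powers of $2$ between $\Lambda\xi$ and $2\Lambda\xi_\ast$. This last quantity detects concentration of energy in small regions. Put
\[
\Psi_u=X+\eta T+\beta(t)N+\eta'Y,\qquad\beta(t)=\min(\eta,a^3e^{t/8}),\quad\eta=\epsilon c\lambda,\quad\eta'=c\lambda/\epsilon .
\]
Initially $Y=0$ and $\Psi_u\le C\sigma'L^2$.

Let $E(t)=C\sigma'L^2e^{c\lambda t/100}$ for $t\le24n$. After that let $E$ decrease at a constant exponential rate to $E(t_\ast)=a^{-\delta/100}\xi_\ast^2$. For $\delta\le c\lambda/100$ this rate is less than $c\lambda/4$. Put $E_u=2^{|u-k|/L}E$.

Stop the analysis when \eqref{eq-range} fails, when a move within distance $\rho_\ast$ of $k$ would be skipped, or when $\Psi_u>2E_u$ for some $u$. Since $\Psi_u\le a^{-10C_1}$ always, only those $u$ with $|u-k|\lesssim nL$ matter. Before the stopping time, the energy within distance $3L$ of $u$ is $O(E_u)$.

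Write $\Dd$ for the drift per unit time, and $Z=\int f(z)^2q(z)1_{\rm good}(z)\,dz$. Up to errors $O(a^{\delta/2}E_u)$,
\begin{align*}
\Dd X&\le-c\lambda Z, & \Dd T&\le-\kappa T+CX+C'\lambda Z,\\
\Dd N&\le-N/4+CX+C\xi^2+C'\lambda Z, & \Dd Y&\le-\kappa Y/2+CX/\Lambda+C'\lambda Z .
\end{align*}
Here $C$ depends only on $D$, and $C'$ depends also on $R$ and $P$. These bounds are obtained as follows.

The bound for $X$ is \eqref{eq-local} together with lemma \ref{lem-gain}.

For $T$, expand the kernel around the position $x$ of the move and use \eqref{eq-tensor}. The functions that occur are $f$ times monomials in $y-x$. By \eqref{eq-range}, freezing $f$ at $x$ changes the mean increment by $O(\mathfrak e\rho_t^3/L\xi^2)$. The same expansion gives $|\Delta T|\lesssim(\rho_t/\xi)^2\xi\sqrt{\mathfrak e}$. With $f$ frozen, apply the estimate \eqref{eq-moment} for $p=4$ and Young's inequality. The growth of $\xi$ contributes $-2\kappa T$.

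For $N$, a halving has $\EM\Delta G=0$, so on average it removes the flux $m_x/2$ at $x$ and nothing elsewhere. A site that cannot be halved has $m_x\le e_x/\xi^2+\Theta^{0.1}a_x^2$. By (ii) the last terms sum to at most $1$ over the support of $f$. Analytic moves are covered by lemma \ref{lem-analytic} (i).

For $Y$, the growth of $\xi$ contributes $-\kappa Y/2$, and a scale leaving the sum only lowers $Y$. By Taylor's formula and \eqref{eq-local}, a move raises $\sum_vl^2F(X_{l,v}/l^2)$ by $O(\mathfrak e\,\xi/l)$ on average. The sum over $l$ is geometric.

Next we claim that, for $t\ge24n$ and up to the same errors,
\begin{equation}
\label{eq-Z}
Z\ge X-C\Bigl(Y+\frac T{\Lambda^2}+\frac{N+T}P\Bigr),
\end{equation}
provided $P$ is large compared with $\sigma'\Lambda^2$. Without the restriction to good points the integral would be $2\pi X$. Points violating the second condition of lemma \ref{lem-gain} contribute at most $C(N+T)/P$, since $(1+|x|)^{-3}$ is integrable.

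Let $l<2\Lambda\xi$ be the smallest scale in $Y$, and let $c_0>0$ be small in terms of $\chi$. Conductances longer than $c_0l$ contribute at most $CT/\Lambda^2$. Suppose that $q(z)>P$ and that at least half of $q(z)$ comes from shorter ones. Choose $v$ with $\chi_{l,v}(z)\ge1/2$. Then $X_{l,v}\gtrsim P\xi^2$, so $X_{l,v}\le2l^2F(X_{l,v}/l^2)$. All the points $z$ assigned to $v$ contribute $O(X_{l,v})$. This proves \eqref{eq-Z}.

Now take $\epsilon$ small in terms of $C$ and $\kappa$, then $\Lambda$ large, then $P$ large. This fixes $R$, $c$ and $C'$. Take $\lambda$ so small that $(2\eta+\eta')C'\le c/2$ and $c\lambda\le\kappa$. The four drift bounds give
\[
\Dd\Psi_u\le-\frac{c\lambda}2Z-\eta\kappa T-\frac\beta8N-\frac{\kappa\eta'}2Y+\frac{c\lambda}{100}X+O(\xi^2+a^{\delta/2}E_u).
\]
Apart from the error term, this is at most $c\lambda\Psi_u/100$ at all times. By \eqref{eq-Z} it is at most $-c\lambda\Psi_u/4$ for $t\ge24n$. So the total drift of $\Psi_u/E_u$ is at most $O(na^{\delta/100})$.

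By \eqref{eq-local} and the bounds for $\Delta T$ and $\Delta m$, the jumps of $\Psi_u$ due to moves are at most $a^{-\delta/200}\xi_\ast^2$. Its predictable quadratic variation grows at rate at most $a^{-\delta/200}\xi_\ast^2E_u$. Since $E_u\ge a^{-\delta/100}\xi_\ast^2$, Freedman's inequality shows that $\Psi_u/E_u$ reaches $2$ with probability at most $\exp(-a^{-\delta/300})$.

So with probability at least $1-a^{40C_1}$ the analysis is not stopped before $t_\ast$. In that event \eqref{eq-range} holds at time $t_\ast$, and $\sum_x\chi_{L,k}(x)^2m_x\le2a^{-\delta/100}/\eta$.

\vspace{.1cm}
\noindent {\bf All centers at once.} Influence travels only along chains of clock rings with increasing times and steps of length at most $3\rho_\ast$. The expected number of chains of $j$ steps ending in a given ball of radius $\rho_\ast$ is at most $(C\rho_\ast^2t_\ast)^j/j!$. So a chain crosses the annulus between the radii $a^{-8C_1}/2$ and $a^{-8C_1}$ around $k$ with negligible probability.

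Call $k$ bad if such a chain exists, or if the process driven only by the clocks in $B(k,a^{-8C_1})$ violates the two final bounds near $k$ by more than a factor $2$. This event has probability at most $2a^{40C_1}$. It is independent of all but $O(a^{-16C_1})$ of the others. By the local lemma there is an outcome in which no $k$ is bad. Its final state has the required properties. \qed

\subsection{End of the proof}

\noindent {\bf Proof of theorem \ref{thm-gap}.} Take the state given by theorems \ref{thm-bounded} and \ref{thm-flux}, for a small $a$. Put $\hat H=A^{-1/2}(H+\Re w)A^{-1/2}$ and $\Kk=(\hat H+i)^{-1}=\frac i2K$. For a real potential $u$ let
\[
T(u)=(\hat H+u)\Kk=1+(u-i)\Kk .
\]
Up to an error $a$ in norm, $\Kk$ has range $\rho$. For the support $B$ of $\chi_{L,k}$ we have $\|\Kk1_B\|_2^2\le J$, where $J=Ca^{-\delta/100}$.

Let $|u|\le1/2$ and $0<h\le1/4$. We claim that there is $t\in[0,h]$ such that
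\begin{equation}
\label{eq-below}
\|T(u+t)\phi\|\gtrsim hJ^{-2}\|\phi\|\qquad\text{for all $\phi$ supported in $B$.}
\end{equation}
Suppose that for each $t_j=jh/m$, $1\le j\le m$, there is a unit vector $\phi_j$ supported in $B$ with $\|T(u+t_j)\phi_j\|\le h/m^2$. The vectors $\psi_j=\Kk\phi_j$ are approximate eigenvectors of the symmetric operator $\hat H+u$. So $|\langle\psi_j,\psi_{j'}\rangle|\le2/m$ for $j\ne j'$, and their Gram matrix has norm at most $3$. Also $\phi_j=(i-u-t_j)\psi_j+O(m^{-2})$. Hence $\|\psi_j\|\ge1/4$, and the Gram matrix of the $\phi_j$ is bounded. It follows that $m/16\le\sum_j\|\Kk\phi_j\|^2\lesssim J$. Taking $m$ a large multiple of $J$ proves the claim.

Color the squares $B$ with nine colors, according to $k/L$ modulo $3$. Start from $u=0$ and $h=1/4$, and treat the colors in turn. For each square of the current color, add the number $t$ of \eqref{eq-below} on its $L/4$-neighborhood. For the next color, take $h$ to be a quarter of the lower bound just obtained. At the end $\|T(u)\phi\|\gtrsim J^{-18}\|\phi\|$ whenever $\phi$ is supported in one of the squares. Therefore, for every $\phi$,
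\[
J^{-36}\|\phi\|^2\lesssim\sum_k\|T(u)\chi_{L,k}\phi\|^2\lesssim\|T(u)\phi\|^2+(\rho/L+a)^2\|\phi\|^2 .
\]
Since $\rho/L=a^{0.999\delta}$ is much smaller than $J^{-18}$, we get $\|T(u)^{-1}\|\lesssim J^{18}$. The potential $W_x=\Re w_x+a_xu_x$ satisfies $|W|\le\varepsilon$ and
\[
\|(H+W)^{-1}\|=\|A^{-1/2}\Kk\,T(u)^{-1}A^{-1/2}\|\lesssim a^{-C_1}J^{18}.
\]
The number $a$ was chosen in terms of $D$ and $\varepsilon$ only. \qed

\section{Proof of theorem \ref{thm-main}}

We return to the tiling $\Tt$. Theorem \ref{thm-main} follows from propositions \ref{prop-energy} and \ref{prop-label}. The proofs use only markers, continuity and gap labeling. So they apply as well to any free minimal $\ZM^2$-action on a Cantor set.

\subsection{A gap at a given energy}

\begin{proposi}
\label{prop-energy}
For every real Hamiltonian $H$ of finite range and every $\varepsilon>0$, there is $W\in C(\Xi,\RM)$ with $\|W\|\le\varepsilon$ such that $H+W$ is invertible.
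\end{proposi}

\proof After rescaling, theorem \ref{thm-gap} applies, with one function $\gamma(\cdot)$, to all restrictions of $H+W$ with $\|W\|\le\varepsilon$. Put $\varepsilon_1=\varepsilon/2$, $\gamma_j=\gamma(\varepsilon_j)$ and $\varepsilon_{j+1}=\min(\varepsilon_j,\gamma_j)/8$. Take colored markers at scale $L$, and the balls of radius $4L$ around them.

Treat the colors in turn. On each ball of color $j$, theorem \ref{thm-gap} gives a potential of size $\varepsilon_j$ which opens the gap $\gamma_j$ for the restriction of the current operator to that ball. These restrictions depend continuously on the tiling, and $\Xi$ is compact and totally disconnected. So the potentials can be chosen locally constant, at the cost of halving the gap.

Later colors reduce the gap by at most $\gamma_j/4$. In the end $\|(H+W)\phi\|\ge\gamma_0\|\phi\|$ for $\phi$ supported in any one ball, with $\gamma_0$ independent of $L$. A quadratic partition of unity subordinate to the balls, with gradients $O(1/L)$, gives $\|(H+W)\phi\|\ge(\gamma_0-C/L)\|\phi\|$ for all $\phi$. Take $L$ large. \qed

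\subsection{A gap with a given label}

\begin{proposi}
\label{prop-label}
Assume that patch frequencies are uniform, and let $t\in\FG\cap(0,1)$. For every real Hamiltonian $H$ of finite range there is an arbitrarily small $W\in C(\Xi,\RM)$ such that $H+W$ has a gap with label $t$.
\end{proposi}

\proof Let $\varepsilon$ be small and $E=\inf\{E':\mathcal N(E')\ge t\}$. If $\mathcal N(E+\varepsilon)=t$, then $H$ already has such a gap. So assume $\mathcal N(E+\varepsilon)>t$. By proposition \ref{prop-energy} there is $W_0$ with $\|W_0\|\le\varepsilon$ such that $H_0=H+W_0-E+2\varepsilon$ is invertible. Then
\[
t_0:=\mathbf t(H_0<0)<t<\mathbf t(H_0\le4\varepsilon).
\]
By gap labeling, $t-t_0=\mathbf m(f)$ for some $f\in C(\Xi,\ZM)$.

Partition the punctures into the Voronoi cells of markers at scale $L$, breaking ties lexicographically. For each cell let $B$ be the set of its punctures at distance at least $\sqrt L$ from the other cells. Let $n_B$ be the sum of $f$ over the whole cell, and put $G_B=1_BH_0^{-1}1_B$.

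By unique ergodicity, as $L\to\infty$, $n_B/|B|$ tends to $t-t_0$ and the eigenvalue distribution of $G_B$ tends to that of $H_0^{-1}$, uniformly in the cell. So for large $L$ we have $n_B\ge1$, and $G_B$ has more than $n_B$ eigenvalues above $1/6\varepsilon$.

By Minami's estimate there is a diagonal matrix $0\le D'\le1$ such that all eigenvalue spacings of $D'-G_B$ are at least $c|B|^{-2}$, with $c$ independent of $L$. Hence there is $u\ge1/6\varepsilon-1$ such that, with $D_B=u+D'$, the matrix $D_B-G_B$ has exactly $n_B$ negative eigenvalues and none within $c|B|^{-2}/2$ of zero. As before, $D_B$ can be chosen locally constant at the cost of halving this distance.

Let $\hat D=\bigoplus D_B$, and let $\iota$ be the inclusion of $\bigoplus\ell^2(B)$. The operator
\[
\begin{pmatrix}H_0&\iota\\ \iota^\ast&\hat D\end{pmatrix}
\]
is congruent both to $(H_0-\iota\hat D^{-1}\iota^\ast)\oplus\hat D$ and to $H_0\oplus(\hat D-\iota^\ast H_0^{-1}\iota)$. By Combes--Thomas, $\hat D-\iota^\ast H_0^{-1}\iota$ differs from $\bigoplus(D_B-G_B)$ by $O(e^{-c'\sqrt L})$. For large $L$ it is therefore invertible, and its negative spectral projection has trace $\mathbf m(f)$.

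Congruence preserves the trace of the negative spectral projection. So $H_0-\iota\hat D^{-1}\iota^\ast$ is invertible, and its gap at $0$ has label $t_0+\mathbf m(f)=t$. The added potential has norm at most $7\varepsilon$. \qed

\noindent {\bf Proof of theorem \ref{thm-main}.} For rational $E$, the set of $V$ such that $E$ is outside the spectrum of $H+V$ is open. It is dense by proposition \ref{prop-energy}. So generically the spectrum is nowhere dense.

An isolated point of the spectrum is an atom of $d\mathcal N$, for any fixed $\mathbf m$. For $\eta>0$ the set of $V$ without atoms of mass $\eta$ or more is open, since $d\mathcal N$ depends weakly continuously on $V$. It is also dense. Indeed, a small locally constant potential makes the spectrum of the restriction to each Voronoi cell simple, and decoupling the cells changes $\mathcal N$ by $O(1/L)$. This proves (i).

Having a gap with a given label is an open condition, and $\FG$ is countable. So (ii) follows from proposition \ref{prop-label}, Baire's theorem and gap labeling. \qed

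\section{Appendix: a reminder on four estimates}

\noindent {\bf Combes--Thomas} \cite{CT73}. In the setting of section \ref{sec-net}, if $a_x\ge b$ for all $x$, with $b\le1$, then $|G_{xy}|\le2b^{-1}e^{-cb|x-y|}$, where $c$ depends only on $D$. By the resolvent identity, changing or removing distant sites therefore has an exponentially small effect on $G$. The inverse of an invertible operator of finite range also decays exponentially.

\vspace{.1cm}
\noindent {\bf Martingales.} Let $M$ be a martingale with $M_0=0$ and predictable quadratic variation at most $v$. Kolmogorov's inequality gives $\PM(\sup|M|\ge x)\le v/x^2$. If the jumps are at most $j$, Freedman's inequality \cite{Fr75} gives $\PM(\sup M\ge x)\le\exp\bigl(-x^2/2(v+jx)\bigr)$. Both hold also for compensated jump processes in continuous time.

\vspace{.1cm}
\noindent {\bf The local lemma} \cite{EL75}. Consider finitely many events of probability at most $p$, each independent of the family of all but $d\ge1$ of the others. If $4pd\le1$, then with positive probability none of them occurs.

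\vspace{.1cm}
\noindent {\bf Minami's estimate} \cite{Mi96,CGK09}. Add independent random variables, uniform on $[0,1]$, to the diagonal of any real symmetric $m\times m$ matrix. The probability that an interval $I$ contains two or more eigenvalues is at most $Cm^2|I|^2$.

\end{document}
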